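# Local Asymptotics of Convex Least Squares in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ noisy values of a convex function on a regular grid in $[0,1]^d$, the convex least squares estimator is the convex function closest to the data. For $d=1$ its limit distribution at a point has been known since 2001, but none has been available for $d\ge2$. In this paper we treat $d=2$ and $d=3$. At every point where the Hessian is continuous and positive definite, the errors in the function and its gradient are of order $n^{-2/(d+4)}$ and $n^{-1/(d+4)}$, with no logarithmic factor. After an explicit normalization they converge in law to the value and gradient of a stationary random field which depends only on $d$. The convergence holds in measure with respect to the location, even within shrinking neighbourhoods of any given point. We also obtain the exact asymptotic constants of the interior $L_p$ errors. The noise is controlled by a multiscale confidence region, and the global fit is localized by placing weights on the residuals.

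*AMS subject classifications:* Primary 62G08, secondary 62G20, 60G60

**Keywords:** convex regression, limit distribution, confidence region, stationary random field

## 1 Introduction

### 1.1 Convex least squares and its local behaviour

Divide $[0,1]^d$ into $n=m^d$ equal cubes with centres $x_i$ and consider data

$$Y_i=f(x_i)+\sigma\xi_i,\qquad i=1,\dots,n,$$

where $f$ is convex and the $\xi_i$ are independent standard Gaussian variables. A convex least squares estimator $\hat f_n$ is any measurable choice of a solution of

$$\text{minimize}\quad\sum_{i=1}^n(Y_i-g(x_i))^2\quad\text{over all convex } g:(0,1)^d\to\mathbb R. \tag{1}$$

For $d=1$ the local behaviour of $\hat f_n$ is well understood. Mammen (1991) obtained the rate $n^{-2/5}$ at a point and Groeneboom, Jongbloed and Wellner (2001) found the limit distribution; see also Ghosal and Sen (2017). Their arguments rest on the distance between successive knots of $\hat f_n$, which has no useful analogue in higher dimensions.

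For $d\ge2$ the estimator is consistent (Seijo and Sen, 2011) and its global risk has been studied in detail (Lim, 2014; Han and Wellner, 2016; Kur, Gao, Guntuboyina and Sen, 2024). The last of these papers shows that least squares is not minimax for $d\ge5$. The multivariate limit distribution has remained an open problem; see the survey of Guntuboyina and Sen (2018).

In this paper we determine the pointwise rate and the limit distribution for $d\le3$. Put

$$H(x)=D^2f(x),\qquad h(x)=\Big(\frac{\sigma^2\sqrt{\det H(x)}}{n}\Big)^{1/(d+4)},$$

and consider the normalized error

$$T_n(x)=\Big(h(x)^{-2}(\hat f_n-f)(x),\ \ h(x)^{-1}H(x)^{-1/2}\nabla(\hat f_n-f)(x)\Big). \tag{2}$$

We show that $T_n(x)$ is bounded in probability at every $x$. We construct a stationary field $U$ on $\mathbb R^d$ and show that the law of $T_n(x)$ approaches that of $(U(0),\nabla U(0))$ for all $x$ outside a set whose measure tends to zero. The exceptional set occupies a vanishing fraction of any window whose width is of larger order than $n^{-1/(d+4)}$. We do not prove that it avoids a prescribed point.

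Our treatment of the noise follows Davies and Meise (2007). They describe the noise by normalized sums of residuals over a multiscale family of sets, and combine this with a bound on the second derivative to obtain pointwise conclusions. Here the bound on the second derivative comes from convexity. Our weights enter the optimality condition of (1) and, like those they attach to the observations, make a global fit act locally.

Three recent works are known to us only by their titles: *Sup-norm convergence rates of nonparametric least squares estimators via local perturbations*, *Risk and bias of least squares in convex and Lipschitz regression* (arXiv:2612.35456) and *On the risk of convex least squares at a strongly convex function* (arXiv:2612.45956). They appear to concern risk bounds and uniform rates. We therefore claim no priority for the uniform rate in Theorem 4.1(b).

### 1.2 Contents

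Section 2 introduces local coordinates and the multiscale description of the noise. Section 3 constructs the weights and defines the limit problem. The rates, the limit distribution and the integrated errors are derived in Section 4.

## 2 Describing the noise

### 2.1 Local coordinates

Throughout, $d\le3$ and $f$ is convex and continuous on $[0,1]^d$. On an open set $O\subset(0,1)^d$ it is twice continuously differentiable with positive definite Hessian. We fix a compact set $K\subset O$. Constants $c,C>0$ may depend on $d,f,K,\sigma$, and $n$ is assumed large.

Inequalities for Hessians are meant in the sense of distributions, and $\nabla$ denotes any subgradient. If $D^2u\succeq-\kappa I$ and $|u|\le a$ on the ball $B(t,s)$, the subgradient inequality gives

$$|\nabla u(t)|\le 2a/s+\kappa s/2. \tag{3}$$

Fix $x_0\in K$ and write $H=H(x_0)$ and $h=h(x_0)$. For a *centre* $x$ with $|x-x_0|\le\rho_0$ put

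$$q_n(t)=h^{-2}f(x+hH^{-1/2}t),\qquad U_n(t)=h^{-2}(\hat f_n-f)(x+hH^{-1/2}t).$$

Let $\rho_n=\rho_0/h$. We choose $\rho_0>0$, independently of $x_0$, so small that the points with $|t|\le4\rho_n$ correspond to points of a fixed compact set $K'\subset O$ and

$$\tfrac12I\preceq D^2q_n(t)\preceq 2I,\qquad |t|\le4\rho_n. \tag{4}$$

In particular $D^2U_n\succeq-2I$ on this ball.

In the new coordinates the design cubes become cells $C_i$ with centres $t_i$, volume $v=h^4/\sigma^2$ and diameter $\ell\asymp v^{1/d}\to0$. We extend them to a tiling of $\mathbb R^d$. We realize the $\xi_i$ as normalized integrals of one white noise over the design cubes. Its normalized image in the new coordinates is a standard white noise $W$ with $W(C_i)=v^{1/2}\xi_i$.

The rescaled residuals are

$$r_i=vh^{-2}(Y_i-\hat f_n(x_i))=W(C_i)-vU_n(t_i).$$

As $\hat f_n$ is a projection onto a convex set,

$$\sum_{i=1}^n r_i\,g(t_i)\le0\quad\text{whenever } q_n+U_n+g \text{ is convex.} \tag{5}$$

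### 2.2 A multiscale confidence region

Let $\bar W$ be the measure with density $W(C_i)/v$ on $C_i$. It represents the residuals of the true function $f$. Put $L(y)=\log(e+|y|)$. For $\mu=W$ or $\mu=\bar W$ and $R>0$ define

$$\|\mu\|_R=\sup_{y\in\mathbb R^d,\ 0<r\le R}\ \frac{|\mu(B(y,r))|}{r^{d/2}\,(R/r)^{1/4}\,L(y/R)}.$$

The event $\|\bar W\|_R\le s$ says that all normalized sums of residuals of $f$ over balls are small, that is, $f$ lies in a multiscale confidence region. The thresholds grow slowly for small and for distant balls. As a result they need not grow with $n$.

**Lemma 2.1.** *For both choices of $\mu$ and all $R,s>0$ we have $P(\|\mu\|_R>s)\le Ce^{-cs^2}$. Moreover $\bar W(B(y,r))-W(B(y,r))\to0$ in probability, locally uniformly in $(y,r)$ and uniformly in the centre.*

**Proof.** Let $\Pi$ denote averaging over the cells. Then $\bar W(B)=W(\Pi1_B)$, and $\Pi$ is a contraction of $L_2$. Both processes are therefore Gaussian, with variances at most $|B|$ and increment variances at most $|B\triangle B'|$. By scaling we may take $R=1$.

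Group the balls according to $2^{-j-1}<r\le2^{-j}$ and the dyadic cube of side $2^{-j}$ containing $y$. Within a group, $2^{jd/2}\mu(B)$ has bounded variance and increment variance at most $C2^j(|y-y'|+|r-r'|)$. By the inequalities of Dudley and Borell its absolute supremum exceeds $C+u$ with probability at most $2e^{-cu^2}$. For large $s$ it follows that

$$P(\|\mu\|_1>s)\le C\sum_{j\ge0}\sum_{z\in\mathbb Z^d}2^{jd}\exp\big(-cs^22^{j/2}L(z)^2\big)\le Ce^{-cs^2}.$$

The second claim follows from $\|\Pi1_B-1_B\|_2\to0$ and the same increment bound. $\square$

Let $A_r$ denote averaging over balls of radius $r$, so that $A_r\mu(y)=\mu(B(y,r))/|B(y,r)|$. The derivative in $r$ of the mean of $g$ over a sphere of radius $r$ is $(r/d)A_r\Delta g$. Integrating this gives

$$g=A_Rg-\int_0^R\frac rd\Big(1-\frac{r^d}{R^d}\Big)A_r\Delta g\,dr.$$

Hence, if $g$ is continuous with compact support and $\Delta g$ is a measure, the integral of $g$ with respect to $\mu=\bar W$ is

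$$\langle\mu,g\rangle=\int (A_R\mu)\,g-\int_0^R\frac rd\Big(1-\frac{r^d}{R^d}\Big)\int A_r\mu\ d(\Delta g)\,dr. \tag{6}$$

For $\mu=W$ we take (6) with $R=1$ as the definition, whenever the integrals converge absolutely. It is linear in $g$, applies to random $g$, and agrees with the Wiener integral for fixed smooth $g$ with sufficient decay.

For $z\in\mathbb Z^d$ let $\kappa_z$ be the smallest number such that $|g|\le\kappa_zR^2$ and $D^2g\succeq-\kappa_zI$ on $B(Rz,4R)$. Put

$$[g]_R=\sum_z\kappa_zL(z).$$

**Lemma 2.2.** *Let $R\ge1$ and $[g]_R<\infty$.*

*(a) For $\mu=\bar W$, and for $\mu=W$ with $R=1$,*
$$|\langle\mu,g\rangle|\le CR^{2+d/2}\|\mu\|_R[g]_R.$$

*(b) We have*
$$\Big|\sum_iW(C_i)g(t_i)-\langle\bar W,g\rangle\Big|\le C(\ell/R)^{1/4}R^{2+d/2}\|\bar W\|_R[g]_R.$$

**Proof.** Let $\zeta\ge0$ be smooth, supported in $B(0,2)$, with $\sum_z\zeta(\cdot-z)=1$. Put $g_z(t)=\zeta(t/R-z)g(t)$. By (3) we have $|\nabla g|\le C\kappa_zR$ on the support of $g_z$, so $D^2g_z\succeq-C\kappa_zI$ on $\mathbb R^d$. It suffices to treat each $g_z$ separately.

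(a) The measure $\Delta g_z$ has total mass zero and is bounded below by $-C\kappa_z$ times Lebesgue measure on its support. Its total variation is therefore at most $C\kappa_zR^d$. On that support

$$|A_r\mu|\le C\|\mu\|_R\,L(z)\,r^{-d/2}(R/r)^{1/4}.$$

We insert these bounds in (6). As $d\le3$, we have $\int_0^Rr^{1-d/2}(R/r)^{1/4}dr\le CR^{2-d/2}$, and the claim follows.

(b) Let $a_i$ be the mean of $g_z$ over $C_i$. Let $b_i$ be its mean over the $2^d$ vertices of the cell dilated by a factor two about $t_i$. These vertices are lattice points. Convexity of $g_z+C\kappa_z|t|^2$ gives

$$g_z(t_i)-C\kappa_z\ell^2\le a_i\le b_i+C\kappa_z\ell^2.$$

We have $\sum_ib_i=\sum_ig_z(t_i)$, and only $O((R/\ell)^d)$ indices contribute. Consequently

$$\sum_i|a_i-g_z(t_i)|\le C\kappa_z\ell^2(R/\ell)^d.$$

Each cell contains a ball of radius $c\ell$ on which $\bar W$ has constant density. For the contributing indices this gives $|W(C_i)|\le C\|\bar W\|_RL(z)\ell^{d/2}(R/\ell)^{1/4}$. We multiply the two bounds and use $2-d/2-1/4\ge1/4$. $\square$

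Regions of this kind are developed in Davies, Kovac and Meise (2009). Thresholds which depend on the scale appear in Dümbgen and Spokoiny (2001), and inequalities combining a multiscale norm with a roughness bound in Grasmair, Li and Munk (2018). Datta, Mukherjee and Sen (2024) use multiscale statistics to construct confidence bands for multivariate convex functions.

## 3 Choosing the weights

### 3.1 The construction

We would like to apply (5) to a function which agrees with a chosen competitor near the centre and with $\hat f_n$ far from it. A sharp transition destroys convexity. If the transition is made with a slowly varying weight, the loss of convexity is small relative to the weight and can be absorbed by the curvature of the competitor.

To start the argument we need only consistency. This is known, but we include a proof for our design.

**Lemma 3.1.** *In probability, $\hat f_n\to f$ uniformly on compact subsets of $(0,1)^d$.*

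**Proof.** Put $u=\hat f_n-f$. Optimality gives

$$n^{-1}\sum u(x_i)^2\le\sigma n^{-1}\sum\xi_iu(x_i). \tag{7}$$

On the event $\sum\xi_i^2\le2n$ the left side is at most $2\sigma^2$. Every cube of side $\delta$ then contains a design point at which $|\hat f_n|\le C_\delta$. By convexity, $\hat f_n$ is bounded and Lipschitz on each interior compact set, uniformly in $n$.

On $[\delta,1-\delta]^d$ we may therefore approximate $u$ by step functions on a fixed fine partition. This shows that the corresponding part of the right side of (7) is $o_P(1)$. By Cauchy–Schwarz the remaining part is $O_P(\delta^{1/2})$. Thus the left side tends to zero, and equicontinuity completes the proof. $\square$

For a small constant $\gamma>0$, to be chosen in Section 4, let

$$G_n=\Big\{\sum\xi_i^2\le2n,\ \ \sup_{K'}|\hat f_n-f|\le\gamma\rho_0^2\Big\}.$$

Then $P(G_n)\to1$, and on $G_n$ we have $|U_n|\le\gamma\rho_n^2$ on $B(0,4\rho_n)$. The weights we use are

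$$\eta_R(t)=(1+|t|^2/R^2)^{-4}.$$

We also fix a smooth $\chi$ with values in $[0,1]$, equal to one on $B(0,1)$ and supported in $B(0,2)$.

**Lemma 3.2.** *There is a constant $c_1>0$ with the following property. Let $1\le R\le\rho\le\rho_n$ and $0<\varepsilon\le1$. Suppose that $D^2(q_n+V)\succeq\varepsilon I$ on $B(0,3\rho)$ and that $w=V-U_n$ satisfies*

$$|w(t)|\le c_1\varepsilon(R+|t|)^2,\qquad|\nabla w(t)|\le c_1\varepsilon(R+|t|),\qquad|t|\le2\rho.$$

*Then on $G_n$*

$$\sum_ir_i\,\chi(t_i/\rho)\,\eta_R(t_i)\,w(t_i)\le C(R/\rho)^8h^{-d-4}. \tag{8}$$

*The constants do not depend on $\gamma$, and $V$ may depend on the data.*

**Proof.** Put $\theta=\chi(\cdot/\rho)\eta_R$ and $F=q_n+U_n$. Then

$$D^2(F+\theta w)=(1-\theta)D^2F+\theta D^2(q_n+V)+\nabla\theta\otimes\nabla w+\nabla w\otimes\nabla\theta+wD^2\theta.$$

The first term is non-negative and the second is at least $\varepsilon\theta I$. We have

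$$|\nabla\eta_R|\le \frac{C\eta_R}{R+|t|},\qquad|D^2\eta_R|\le \frac{C\eta_R}{(R+|t|)^2}.$$

Those remaining terms in which $\chi$ is not differentiated are therefore bounded by $Cc_1\varepsilon\theta$. For small $c_1$ they are absorbed by the second term. The terms in which $\chi$ is differentiated are supported in $\rho\le|t|\le2\rho$ and bounded by $C(R/\rho)^8$.

Hence $F+\theta w+C(R/\rho)^8|t|^2$ is convex and we may apply (5). It remains to bound $\sum r_i|t_i|^2$. On $G_n$ we have $\sum(Y_i-\hat f_n(x_i))^2\le2n\sigma^2$. As $|t_i|\le C/h$ and $nv\asymp h^{-d}$, we obtain $\sum|r_i||t_i|^2\le Ch^{-d-4}$. $\square$

Local perturbations of least squares estimators go back at least to Dümbgen, Freitag and Jongbloed (2004); see also Schmidt-Hieber and Zamolodtchikov (2024). The use of a weight as above is modelled on Caccioppoli's inequality for elliptic equations.

### 3.2 The limit problem

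Let $\mathcal V$ be the set of functions $V$ on $\mathbb R^d$ such that $|t|^2/2+V(t)$ is convex and $\sup|V|/L<\infty$. By (3) these also satisfy $\sup|\nabla V|/L<\infty$. Hence

$$[\eta_RV]_1=O(R^d\log^2R),\qquad R\to\infty. \tag{9}$$

The sum of squares over the whole of $\mathbb R^d$ is infinite, so we impose the optimality condition per unit volume. We call $U\in\mathcal V$ a *solution* for $W$ if

$$\limsup_{R\to\infty}R^{-d}\,\big\langle W-U,\ \eta_R(V-U)\big\rangle\le0\qquad\text{for all }V\in\mathcal V, \tag{10}$$

where $\langle U,g\rangle=\int Ug$.

We regard $U$ as an element of $C(\mathbb R^d)$ and $W$ as the continuous function $(y,r)\mapsto W(B(y,r))$ on $\mathbb R^d\times(0,1]$. Both spaces carry the topology of locally uniform convergence. The set of pairs satisfying (10) is then universally measurable.

A *stationary solution* is a random pair $(U,W)$ such that $W$ is white noise, (10) holds almost surely, and the law of the pair is invariant under translations.

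**Lemma 3.3.** *There is at most one law of a stationary solution. Under it, $U=\Phi(W)$ for a measurable map $\Phi$ which commutes almost surely with each translation.*

**Proof.** Take two stationary solutions, possibly with the same law. Realize them as $(U,W)$ and $(U',W)$, with $U$ and $U'$ conditionally independent given $W$. The conditional laws are equivariant under translations, so the triple is stationary.

We apply (10) to $U$ with $V=U'$, and to $U'$ with $V=U$. On adding, the noise cancels and we obtain

$$R^{-d}\int\eta_R(U-U')^2\to0\quad\text{almost surely.}$$

By stationarity the expectation of $R^{-d}\int\eta_R\min\{1,(U-U')^2\}$ equals

$$E\min\{1,(U(0)-U'(0))^2\}\int\eta_1.$$

By bounded convergence this is zero. Thus $U=U'$ almost surely. Two conditionally independent variables can coincide only if their conditional laws are the same point mass, and the claims follow. $\square$

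The conditionally independent coupling is the device of Yamada and Watanabe (1971). Arguments which play a volume term against a boundary term in a stationary random medium are familiar from Aizenman and Wehr (1990).

## 4 Asymptotics

### 4.1 Rates of convergence

**Theorem 4.1.**

*(a) For all $x_0\in K$, all centres $x$ and all $s\ge1$,*

$$P\Big(G_n,\ \sup_{|t|\le2}\big(|U_n(t)|^{1/2}+|\nabla U_n(t)|\big)>s\Big)\le Ce^{-cs^{d+4}}.$$

*In particular, at every $x\in O$,*

$$(\hat f_n-f)(x)=O_P(n^{-2/(d+4)}),\qquad\nabla(\hat f_n-f)(x)=O_P(n^{-1/(d+4)}).$$

*(b) The suprema over $K$ of these two errors are $O_P((\log n/n)^{2/(d+4)})$ and $O_P((\log n/n)^{1/(d+4)})$ respectively.*

**Proof.** (a) Fix $\beta\le1/9$ with $33\beta^{1/2}\le c_1/2$, and let $\gamma\le\beta$. We work on $G_n$. Put $S(r)=\sup_{|t|\le r}|U_n(t)|$. Let $R$ be the largest power of two in $[1,\rho_n]$ with $S(R)>\beta R^2$. If there is none, put $R=1$.

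For $R\le r\le4\rho_n$ we have $S(r)\le4\beta r^2$. To see this, use the next power of two above $r$ if it is at most $\rho_n$, and the definition of $G_n$ otherwise. Applying (3) with radius $\beta^{1/2}(R+|t|)$ we obtain

$$|U_n(t)|\le4\beta(R+|t|)^2,\qquad|\nabla U_n(t)|\le33\beta^{1/2}(R+|t|),\qquad|t|\le2\rho_n. \tag{11}$$

It therefore suffices to bound the tail of $R$.

Suppose $R>1$. Then $\beta R^2<S(R)\le\gamma\rho_n^2$, so $R/\rho_n\le(\gamma/\beta)^{1/2}$. By (4) and (11), Lemma 3.2 applies with $V=0$, $\varepsilon=1/2$ and $\rho=\rho_n$. With $\theta=\chi(\cdot/\rho_n)\eta_R$ it gives

$$v\sum_i\theta(t_i)U_n(t_i)^2\le\sum_iW(C_i)\,\theta(t_i)U_n(t_i)+CR^{d+4}(R/\rho_n)^{4-d}. \tag{12}$$

At some point of $B(0,R)$ we have $|U_n|>\beta R^2$. By (11) we have $|U_n|\ge\beta R^2/2$ on a ball of radius $cR$ about this point. On this ball $\theta\ge c$. The left side of (12) is thus at least $cR^{d+4}$. We now choose $\gamma$ so small that the last term of (12) is at most half of this.

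By (11) and $D^2U_n\succeq-2I$, the function $g=\theta U_n$ has $\kappa_z\le C(1+|z|)^{-6}$ at scale $R$. Hence $[g]_R\le C$. By Lemma 2.2 the noise term in (12) is at most $CR^{2+d/2}\|\bar W\|_R$. We conclude that

$$\|\bar W\|_R\ge cR^{2+d/2}.$$

In other words, a large error at scale $R$ forces $f$ out of the confidence region at that scale. For $s>1$, Lemma 2.1 gives

$$P(G_n,\ R\ge s)\le\sum_{j:\,2^j\ge s}C\exp\big(-c2^{j(d+4)}\big)\le Ce^{-cs^{d+4}}.$$

Together with (11) this proves (a).

(b) Cover $K$ by $O(n)$ of the ellipsoids $\{x_0+hH^{-1/2}t:|t|\le2\}$ and apply (a) with $s=(C\log n)^{1/(d+4)}$. $\square$

### 4.2 The limit distribution

Let $T_n(x)$ be as in (2). For the field $U$ of part (a) below, let $D_n(x)$ be the bounded Lipschitz distance between the laws of $T_n(x)$ and $(U(0),\nabla U(0))$.

**Theorem 4.2.**

*(a) A stationary solution $U=\Phi(W)$ exists, and it is unique. Its law depends only on $d$. It is ergodic and almost surely differentiable at $0$. Moreover*

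$$EU(0)=0,\qquad EU(0)^2>0,\qquad P(|U(0)|>s^2)\le Ce^{-cs^{d+4}}.$$

*(b) Let $x_0\in O$, and let $\delta_n\to0$ with $\delta_nn^{1/(d+4)}\to\infty$. Then*

$$(2\delta_n)^{-d}\int_{x_0+[-\delta_n,\delta_n]^d}D_n(x)\,dx\to0.$$

*(c) We have $\int_KD_n(x)\,dx\to0$. In particular, if $X$ has a density on $O$ and is independent of the data, then $T_n(X)$ converges in law to $(U(0),\nabla U(0))$.*

**Proof.** We may assume $x_0\in K$. We use the random centre $x=x_0+\delta_nZ$, where $Z$ is uniform on $[-1,1]^d$ and independent of the noise. Given $Z$, the process $W$ is white noise. To regard $U_n$ as an element of $C(\mathbb R^d)$, we multiply $\hat f_n-f$ by a fixed continuous cut-off equal to one on $K'$. This does not affect any of the formulae below.

*Tightness.* Put $\rho=h^{-15/16}$ and

$$M_n=\sup_{|t|\le3\rho}\big(|U_n(t)|+|\nabla U_n(t)|\big)/L(t).$$

We apply Theorem 4.1(a) at the centres $x+hH^{-1/2}z$ with $z\in\mathbb Z^d$ and $|z|\le4\rho$. These are admissible because $h\rho\to0$. For large $s$ this gives

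$$P(G_n,\ M_n>s)\le C\sum_z\exp\big(-c(sL(z))^{(d+4)/2}\big).$$

Hence $M_n$ is tight, and by the Arzelà–Ascoli theorem so is $U_n$. By Lemma 2.1 the tuple $(U_n,W,\bar W,M_n,\|\bar W\|_1,1_{G_n})$ is tight.

Consider any subsequence along which it converges in law. By Skorokhod's theorem we may assume that the convergence is almost sure. Then $U_n\to U$ and $\bar W\to W$ locally uniformly, where $W$ now denotes the limiting white noise. The sequences $M_n$ and $\|\bar W\|_1$ are bounded, and $G_n$ holds eventually. As $D^2q_n\to I$ uniformly on $B(0,3\rho)$, we have $U\in\mathcal V$.

*The limit is a solution.* Fix a realization and a function $V\in\mathcal V$. Let $R$ be large and put $\varepsilon=R^{-1/2}$. For large $n$,

$$D^2\big(q_n+(1-\varepsilon)V\big)\succeq(\varepsilon/2)I\quad\text{on }B(0,3\rho).$$

The function $w_n=(1-\varepsilon)V-U_n$ satisfies $|w_n|+|\nabla w_n|\le ML$ on this ball, with $M$ independent of $n$ and $R$. Since $L(t)/(R+|t|)\le C\log(e+R)/R$, the hypotheses of Lemma 3.2 hold with $\varepsilon/2$ in place of $\varepsilon$ once $R$ is large enough. With $g_n=\chi(\cdot/\rho)\eta_Rw_n$ we obtain

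$$\sum_iW(C_i)g_n(t_i)-v\sum_iU_n(t_i)g_n(t_i)\le CR^8h^{15/2-d-4}. \tag{13}$$

We keep $R$ fixed and let $n\to\infty$. The right side tends to zero because $d\le3$. The functions $g_n$ converge locally uniformly to $g=\eta_R((1-\varepsilon)V-U)$. Each $g_n$ is a difference of two functions whose constants at scale one satisfy $\kappa_z\le C'(1+|z|)^{-8}L(z)$, with $C'$ independent of $n$.

The second sum in (13) is a Riemann sum and converges to $\int Ug$. By Lemma 2.2(b), the first sum differs from $\langle\bar W,g_n\rangle$ by $o(1)$.

It remains to pass to the limit in (6) with $R=1$. For each $r$ we have $A_r\bar W\to A_rW$ locally uniformly. The measures $\Delta g_n$ converge vaguely to $\Delta g$, and their variation on $B(z,1)$ is at most a constant times $(1+|z|)^{-8}L(z)$, uniformly in $n$. The bound on $\|\bar W\|_1$ permits dominated convergence in $z$ and $r$. Thus $\langle\bar W,g_n\rangle\to\langle W,g\rangle$.

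We have shown that, for all large $R$,

$$\langle W-U,\eta_R(V-U)\rangle\le R^{-1/2}\langle W-U,\eta_RV\rangle.$$

By Lemma 2.2(a) and (9) the right side is $O(R^{d-1/2}\log^2R)$. This proves (10).

*The limit is stationary.* Moving the centre by $hH^{-1/2}t$ translates both $U_n$ and $W$ by $t$. It changes the law of the centre by $O(h/\delta_n)=o(1)$ in total variation. Hence $(U,W)$ is a stationary solution.

This proves existence. By Lemma 3.3 all subsequential limits are the same, so on the original probability space $(U_n,W)$ converges in law to $(\Phi(W),W)$. The law of $W$ does not depend on $n$. By Lusin's theorem $\Phi$ is continuous on compact sets of probability arbitrarily close to one. It follows that

$$U_n-\Phi(W)\to0\quad\text{locally uniformly, in probability.} \tag{14}$$

*The remaining claims of (a).* The definition of a stationary solution involves only $d$. The field $U$ is ergodic because it is an equivariant function of white noise. It is locally Lipschitz, so by Rademacher's theorem and stationarity it is almost surely differentiable at $0$. The tail bound follows from Theorem 4.1(a).

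Take $V=U\pm1$ in (10). In probability we have $R^{-d}\langle W,\eta_R\rangle\to0$, and the mean ergodic theorem gives $R^{-d}\int\eta_RU\to EU(0)\int\eta_1$. Therefore $EU(0)=0$.

Suppose that $U\equiv0$. Let $\psi\ne0$ be smooth and supported in the open unit cube, with $-I\preceq D^2\psi\preceq I$. Put $\psi_z=\psi(\cdot-z)$ and

$$V=\sum_z\operatorname{sign}(\langle W,\psi_z\rangle)\,\psi_z\in\mathcal V.$$

Then $R^{-d}\langle W,\eta_RV\rangle$ is a normalized sum of independent terms. It converges in probability to $E|\langle W,\psi\rangle|\int\eta_1>0$, which contradicts (10). Hence $EU(0)^2>0$.

*Proof of (b).* Under locally uniform convergence of convex functions, subgradients converge at every point where the limit is differentiable. Hence (14) implies

$$(U_n(0),\nabla U_n(0))-(\Phi(W)(0),\nabla\Phi(W)(0))\to0$$

in probability. Given $Z$, the second pair has exactly the law of $(U(0),\nabla U(0))$. The first pair differs from $T_n(x)$ by a linear map which tends to the identity, since $H(x)\to H(x_0)$. Thus $ED_n(x_0+\delta_nZ)\to0$, which is (b).

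*Proof of (c).* Let $K^+\subset O$ be a compact neighbourhood of $K$. For large $n$, Fubini's theorem gives

$$\int_KD_n(x)\,dx\le\int_{K^+}ED_n(x_0+\delta_nZ)\,dx_0.$$

The right side tends to zero by (b) and bounded convergence. The last claim follows on exhausting $O$ by compact sets. $\square$

We note what is missing at a prescribed point. With the fixed centre $x=x_0$, the same proof shows that $U_n$ is tight and that every subsequential limit $U'$ satisfies (10). Therefore $R^{-d}\int\eta_R(U'-\Phi(W))^2\to0$. The random centre is used only to make the limit stationary. We have not excluded that $U'$ differs from $\Phi(W)$ near the origin.

### 4.3 Integrated errors

**Theorem 4.3.** *For every $p\ge1$, in probability,*

$$n^{2p/(d+4)}\int_K|\hat f_n-f|^p\ \longrightarrow\ E|U(0)|^p\,\sigma^{4p/(d+4)}\int_K\big(\det D^2f\big)^{p/(d+4)}.$$

**Proof.** We apply the preceding results to a compact neighbourhood of $K$ in $O$. Put $e_n=n^{2p/(d+4)}|\hat f_n-f|^p$. By Theorem 4.1(a), the variables $e_n(x)1_{G_n}$ are bounded in $L_2$, uniformly in $x$ in this neighbourhood.

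With $\delta_n$ as in Theorem 4.2(b), let $m_n(x_0)$ be the mean of $e_n$ over $x_0+[-\delta_n,\delta_n]^d$. If $E_Z$ denotes expectation over $Z$ alone, then

$$m_n(x_0)=(\sigma^4\det H(x_0))^{p/(d+4)}\,E_Z|U_n(0)|^p.$$

By (14) and uniform integrability we may replace $U_n(0)$ by $\Phi(W)(0)$, with an error which tends to zero in $L_1$ on $G_n$. By equivariance, $E_Z|\Phi(W)(0)|^p$ is the mean of one copy of $|U|^p$ over a parallelepiped of fixed shape and size $\delta_n/h\to\infty$. It converges in $L_1$ to $E|U(0)|^p$ by the mean ergodic theorem.

Integrating over $x_0\in K$ and using dominated convergence, we see that $1_{G_n}\int_Km_n$ converges in $L_1$ to the stated limit. Finally,

$$E\,1_{G_n}\Big|\int_Km_n-\int_Ke_n\Big|\le C\int\big|1_K(y)-E\,1_K(y-\delta_nZ)\big|\,dy\to0$$

by the continuity of translation in $L_1$. $\square$

As $U(0)$ is not degenerate, the limit is positive whenever $K$ has positive measure. The rate $n^{-2/(d+4)}$ is therefore exact at every function $f$ satisfying our assumptions, and not only in the worst case.
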